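\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\A}{{\bf A}}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}

\begin{document}

\title[Congruence Subgroups of Quaternion Groups]
{\bf On the Congruence Subgroup Property for Quaternion Groups and
Hecke Operators on Noncongruence Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a quaternion division algebra over a totally real field,
split at no more than one real place. We prove that the
$S$-arithmetic subgroups of $SL_1(D)$ have the congruence subgroup
property in all the cases predicted by Serre. This includes every
quaternion division algebra over ${\bf Q}$. As a consequence, Atkin's
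conjecture on Hecke operators for noncongruence subgroups holds for
cocompact arithmetic Fuchsian groups.
\end{abstract}

\maketitle \baselineskip=18pt

\section{\bf Introduction}

A basic question about an arithmetic group is whether all of its
finite quotients come from reduction modulo ideals. Let $G$ be an
absolutely almost simple, simply connected group over a number field
$F$. Let $S$ be a finite set of places which contains the archimedean
ones, and assume that $G$ is isotropic at the finite places of $S$.
The difference between the profinite and the congruence completions of
$G(O_S)$ is measured by the congruence kernel. Serre's conjecture
\cite{S1} predicts that this kernel is finite when
$\sum_{v\in S}\mathrm{rank}_{F_v}G\ge2$.

Two methods have been successful. The first uses the unipotent
elements of $G(F)$, and it proves the conjecture when $G$ is isotropic
over $F$. See \cite{B-M-S}, \cite{Me}, \cite{S1} and \cite{R}. The
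second goes back to Kneser \cite{K}. It uses the action of $G$ on a
quadric or a similar variety, and applies to many anisotropic groups.
We refer to \cite{P-R1} for a survey. Neither method applies to the
group $SL_1(D)$ of elements of norm one in a quaternion division
algebra $D$, whose proper connected subgroups are all tori. For this
group the closest earlier result concerns {\it infinite} sets $S$.
Prasad and Rapinchuk \cite{P-R2} proved that the congruence kernel is
trivial when $S$ contains almost all the places with a given Frobenius
class in some finite Galois extension of $F$. As far as we know, the
conjecture has not been proved for any pair $(D,S)$ with $S$ finite.

The problem is closely related to the theory of Hecke operators. Let
$\Lambda$ be a congruence subgroup of $SL_1(D)$, and let $v$ be a
finite place, prime to the level, at which $D$ splits. Inverting $v$
replaces $\Lambda$ by an amalgam
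\begin{equation}\label{intro1}
\Lambda_v=\Lambda *_{\Lambda\cap\Lambda'}\Lambda'
\end{equation}
When $\Lambda$ is the fundamental group of a Shimura curve, a finite
quotient of $\Lambda_v$ is therefore a cover of this curve which is
compatible with the Hecke correspondence at $v$.

We recall three appearances of this relation. Atkin conjectured that
Hecke operators act on forms for a noncongruence subgroup of
$SL_2({\bf Z})$ only through the trace to its congruence closure. This
was proved by Serre, Thompson \cite{T} and Berger \cite{Be}, using the
congruence subgroup property of $SL_2({\bf Z}[1/p])$. The second is
Ihara's lemma, which concerns the abelian quotients of \eqref{intro1}.
For Shimura curves it was proved under additional hypotheses by Diamond
and Taylor \cite{D-T}, and by Manning and Shotton \cite{M-S}. The third
is Ihara's theorem \cite{I1}, \cite{I2}. It identifies the finite
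quotients of $\Lambda_v$ with those covers of the reduction of the
curve at $v$ in which all the supersingular points split.

In this paper $F$ is totally real and $D$ splits at no more than one
real place. We prove that if $D$ splits at all the finite places of
$S$, and at two or more places of $S$ in all, then every subgroup of
finite index in $SL_1(D)(O_S)$ is a congruence subgroup. For
$F={\bf Q}$ this is the full higher rank conjecture for quaternion
algebras. For example, it applies to $SL_1(D)({\bf Z}[1/p])$ when $D$
is indefinite and split at $p$. It also applies to the Hamilton
quaternions of norm one over ${\bf Z}[1/pp']$, where $p$ and $p'$ are
distinct odd primes. We do not treat algebras which split at two real
places, fields with a complex place, or algebras of higher degree.

The idea is to pass from one place to infinitely many. Suppose that a
cover of a Shimura curve is compatible with the Hecke correspondence at
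one place $v_1$. We reduce it at {\it another} place $v$. If the
Frobenius of $v$ in a large enough number field is complex conjugation,
then the reduction of a fixed CM point is supersingular and splits in
the cover. The correspondence at $v_1$ connects all the supersingular
points, and so all of them split. By Ihara's argument the cover is then
compatible with the correspondence at $v$. This holds for a set of
places $v$ to which \cite{P-R2} applies. The gluing argument in
Proposition \ref{glue} is due to Ihara. Hecke orbits of supersingular
points in an auxiliary characteristic were used, in a different way, in
\cite{D-T}.

Section two fixes the notation and collects what we need about Shimura
curves. In Section three we carry out the passage from $v_1$ to $v$,
first for indefinite and then for totally definite algebras. The
congruence subgroup property is Theorem \ref{csp} in Section four. In
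Section five we derive Ihara's lemma and Atkin's conjecture.

\section{\bf Quaternion Groups and Shimura Curves}

\subsection{\bf General Notations}

Let $F$ be a totally real field. Let $D$ be a quaternion division
algebra over $F$ which splits at no more than one real place, and let
$\nu$ be its reduced norm. We write $G=SL_1(D)$ and $H=D^*/F^*$, viewed
as algebraic groups over $F$. Fix a maximal order $R$ of $D$. It
defines the groups $G(O_S)$ and their principal congruence subgroups.
At each finite place $v$ where $D$ splits we identify $R_v$ with
$M_2(O_v)$. We then put
$w_v=\left(\begin{smallmatrix}0&1\\ \varpi_v&0\end{smallmatrix}\right)$,
where $\varpi_v$ is a uniformizer. We shall use that $SL_2(F_v)$ is
perfect and has no proper subgroup of finite index.

Fix a place $v_0$ at which $D$ splits. If $D$ splits at a real place we
take this place, and call $D$ indefinite. Otherwise $D$ is totally
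definite and $v_0$ is finite. Let $S_0$ consist of $v_0$ and the real
places. Let $\A_0$ be the ring of adeles outside $S_0$, and $\A_f$ the
ring of finite adeles. A superscript $v$ indicates that the component
at $v$ is omitted. By strong approximation, $G(F)$ is dense in
$G(\A_0)$. We denote by $H(F)^+$ the group of elements of $H(F)$ whose
norm is totally positive.

By a {\it level} we mean a compact open subgroup $K=\prod K_v$ of
$H(\A_0)$ such that one of the factors $K_v$ is torsion free. The group
$$\Gamma_K=H(F)^+\cap K$$
is then torsion free. A place $v\notin S_0$ is {\it good} for $K$ if
$D$ splits at $v$ and $K_v=PGL_2(O_v)$. For such $v$ we put
$$K'(v)=w_vKw_v^{-1}\ \ \ \ \ \ \ \ K_0(v)=K\cap K'(v)$$
Let $Q$ be a finite group. We say that a homomorphism
$\rho:\Gamma_K\to Q$ {\it extends at $v$} if there is a homomorphism
$\rho':\Gamma_{K'(v)}\to Q$ which agrees with $\rho$ on
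$\Gamma_{K_0(v)}$.

We also need the corresponding subgroups of $G(F)$. Let $U=\prod U_v$
be a compact open subgroup of $G(\A_0)$, and put $\Lambda=G(F)\cap U$.
Let $P$ be a set of places outside $S_0$ at which $D$ splits and
$U_v=SL_2(O_v)$. Let $U_P$ be the subgroup of $G(\A_0)$ generated by
$U$ and the groups $G(F_v)$ with $v\in P$, and put
$\Lambda_P=G(F)\cap U_P$. When $P=\{v\}$ we write $\Lambda_v$.

\begin{lemma}\label{amalgam}
Let $\Lambda'=G(F)\cap w_vUw_v^{-1}$. Then $\Lambda_v$ is the amalgam
\eqref{intro1}. If $\rho$ is a homomorphism from $\Lambda_v$ to a
finite group, then $\rho(\Lambda_v)=\rho(\Lambda)$.
\end{lemma}

\begin{proof}
The group $\Lambda_v$ is dense in $SL_2(F_v)$. Hence it acts on the
tree of this group with an edge as a fundamental domain, and the first
claim follows. See \cite{S2}, II.1.4. The closure of $\ker\rho$ has
finite index in $SL_2(F_v)$, and so $\ker\rho$ is dense. Thus
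$\Lambda_v=(\ker\rho)\Lambda$.
\end{proof}

\subsection{\bf The Reduction of Shimura Curves}

Assume that $D$ is indefinite. Embed $F$ in ${\bf C}$ by $v_0$, and let
$\fh$ be the upper half plane. For a level $K$, let $M_K$ be the
canonical model over $F$ of the projective curve
$$M_K({\bf C})=H(F)^+\backslash\bigl(\fh\times H(\A_f)/K\bigr)$$
The reduced norm identifies its set of geometric components with
\begin{equation}\label{comp}
F_+^*\backslash \A_f^*/(\A_f^*)^2\nu(K)
\end{equation}
where $F_+^*$ is the group of totally positive elements. The component
of the identity is $X_K=\Gamma_K\backslash\fh$. By a {\it $Q$-cover} we
mean an \'etale $Q$-torsor, which need not be connected. Isomorphism
classes of $Q$-covers of $X_K$ correspond to conjugacy classes of
homomorphisms $\Gamma_K\to Q$.

Let $v$ be good for $K$. There are two maps
$\pi_1,\pi_2:M_{K_0(v)}\to M_K$, given by $\pi_1[z,h]=[z,h]$ and
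$\pi_2[z,h]=[z,hw_v]$. By \eqref{comp} we have
$\pi_1^{-1}(X_K)=X_{K_0(v)}$. The component of $M_K$ which contains the
points $[z,w_v]$ is isomorphic to $\Gamma_{K'(v)}\backslash\fh$. Under
this isomorphism, the restriction of $\pi_2$ to $X_{K_0(v)}$ is the
natural projection.

Let $q$ be the order of the residue field of $v$. Let $B$ be the
totally definite algebra obtained from $D$ by changing the invariants
at $v_0$ and $v$. Let $B^0$ be the subgroup of $B^*/F^*$ whose norms
have even valuation at $v$. It embeds in $H(\A_f^v)$. We quote the
following.

\begin{proposition}\label{model}
The curve $M_K$ has a smooth proper model over $O_v$, which is
functorial in $K^v$. Let $\overline M_K$ be its special fiber, and let
$\Fr$ be the $q$-th power Frobenius. There is a finite set of geometric
points of $\overline M_K$, the supersingular points, with the following
properties.

{\bf 1)}\ The curve $M_{K_0(v)}$ has a proper flat model over $O_v$ to
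which $\pi_1$ and $\pi_2$ extend. Its special fiber is the union of two
copies of $\overline M_K$, which cross transversally above the
supersingular points and nowhere else. The pair $(\pi_1,\pi_2)$ is
$(1,\Fr)$ on the first copy, and $(\Fr,1)$ on the second.

{\bf 2)}\ The supersingular points are rational over ${\bf F}_{q^2}$.
They are in bijection with $B^0\backslash H(\A_f^v)/K^v$, compatibly
with the projections as $K^v$ varies. The points $[h]$ and $[h']$ lie
on the same geometric component if and only if $\nu(h)$ and $\nu(h')$
have the same image in \eqref{comp}.

{\bf 3)}\ A point with complex multiplication by a quadratic extension
of $F$ in which $v$ is inert has supersingular reduction.
\end{proposition}

These results are due to Carayol \cite{Ca}, Sections 9--11. For part
{\bf 1)} see also \cite{J}, and \cite{Bu} when $F={\bf Q}$. For parts
{\bf 2)} and {\bf 3)} see also \cite{C-V}, Section 3. A summary is
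given in \cite{N}, Section 1.

They are usually stated for the group $D^*$ and a sufficiently small
level away from $v$. Our curves are quotients of those by a finite
group of Hecke operators away from $v$, which includes the central
ones. The quotient maps remain \'etale on the models. Indeed, on a
smooth proper curve of genus at least two, an automorphism with no
fixed point on the generic fiber has none on the special fiber. Since
the center acts trivially on $M_K$, no central operator appears in
{\bf 1)} or {\bf 2)}.

\subsection{\bf Uniformization at a Finite Place}

Now assume that $D$ is totally definite. Let $\widetilde D$ be the
indefinite algebra obtained by changing the invariants of $D$ at $v_0$
and at one real place. Put $\widetilde H=\widetilde D^*/F^*$. The group
$\widetilde H(F_{v_0})$ is compact, and we may identify
$\widetilde H(\A_f^{v_0})$ with $H(\A_0)$. A level $K$ for $D$ then
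gives a level $\widetilde K=K\times\widetilde H(F_{v_0})$ for
$\widetilde D$.

Let ${\bf C}_{v_0}$ be the completion of an algebraic closure of
$F_{v_0}$, and let $\Omega$ be Drinfeld's upper half plane over it.
This is a connected rigid analytic space. The theorem of Cherednik and
Drinfeld (see \cite{Ce}, \cite{B-C} and \cite{V}) gives isomorphisms
\begin{equation}\label{unif}
(M_{\widetilde K}\otimes_F{\bf C}_{v_0})^{an}\simeq
H(F)\backslash\bigl(\Omega\times H(\A_0)/K\bigr)
\end{equation}
which are compatible with the projections and with translations by
$H(\A_0)$.

Embed the algebraic closure of $F$ in ${\bf C}$ into ${\bf C}_{v_0}$,
over $F$. This identifies the components and the finite \'etale covers
over the two fields. By \eqref{comp}, the group $H(\A_0)$ acts
transitively on the inverse limit of the sets of components. We may
therefore change our identification by an inner automorphism, so that
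for every $K$ the component $X_{\widetilde K}$ corresponds under
\eqref{unif} to $\Gamma_K\backslash\Omega$.

\section{\bf From One Place to Infinitely Many}

Call a set of places of $F$ a {\it progression} if, up to finitely many
places, it is the set of all places having a given Frobenius class in a
given finite Galois extension of $F$. The goal of this Section is

\begin{theorem}\label{spread}
Let $K$ be a level, and let $\rho:\Gamma_K\to Q$ be a homomorphism to a
finite group. Suppose that $\rho$ extends at one good place $v_1$. Then
$\rho$ extends at every place of some progression of good places.
\end{theorem}

\subsection{\bf On the Splitting of Supersingular Points}

In this subsection and the next, $D$ is indefinite. Write
$$X=X_K\ \ \ \ \ \ X'=X_{K'(v_1)}\ \ \ \ \ \ X_0=X_{K_0(v_1)}$$
Let $Y$ be the $Q$-cover of $X$ defined by $\rho$. By assumption there
are a $Q$-cover $Y'$ of $X'$ and an isomorphism $\alpha$ between the
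pullbacks of $Y$ and $Y'$ to $X_0$. Choose a totally imaginary
quadratic extension $E$ of $F$ which embeds in $D$, and a point $x_0$
of $X$ with complex multiplication by $E$.

All of these objects are defined over the algebraic numbers. Fix a
finite Galois extension $L\subset{\bf C}$ of $F$, containing $E$, which
is large enough in the following sense. The components $X$, $X'$ and
$X_0$, the $Q$-covers $Y$ and $Y'$, and the isomorphism $\alpha$ are
defined over $L$. Moreover $x_0$, and all the points of $Y$ above it,
are rational over $L$. Let $c\in\mathrm{Gal}(L/F)$ be complex
conjugation. It has order two, and it is nontrivial on $E$.

A smooth proper model of a curve of genus at least two is unique.
Hence, for almost all places $\lambda$ of $L$, the covers $Y$ and $Y'$
extend to $Q$-covers of the models of Proposition \ref{model} over the
complete local ring $O_\lambda$. The isomorphism $\alpha$ extends as
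well. Let $P$ be the set of good places $v\ne v_1$, unramified in $L$,
such that these extensions exist at every place above $v$ and some
$\lambda\mid v$ has Frobenius $c$. This set is a progression.

Fix $v\in P$ and such a $\lambda$. The residue field of $\lambda$ is
${\bf F}_{q^2}$, and $c$ induces on it the $q$-th power map. We denote
reduction modulo $\lambda$ by a bar. A supersingular point is said to
{\it split} in a cover if all the points above it are rational over
${\bf F}_{q^2}$.

\begin{proposition}\label{split}
Every supersingular point of $\overline X$ splits in $\overline Y$.
\end{proposition}

\begin{proof}
Consider the bipartite graph whose vertices are the supersingular
points of $\overline X$ and of $\overline X{}'$. Its edges are the
supersingular points of $\overline X_0$, and each edge joins its two
images. Let $z$ be an edge, with images $x$ and $x'$. By Proposition
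\ref{model} part {\bf 2)}, all three points are rational over
${\bf F}_{q^2}$. Specializing $\alpha$ at $z$ gives an isomorphism
$\overline Y_x\simeq\overline Y{}'_{x'}$ over ${\bf F}_{q^2}$. Hence
$x$ splits in $\overline Y$ if and only if $x'$ splits in
$\overline Y{}'$.

The place $v$ is inert in $E$, and so $\overline x_0$ is supersingular.
It splits in $\overline Y$ by the choice of $L$. Thus it is enough to
join any two supersingular points $[h]$ and $[h']$ of $\overline X$ by
a path in the graph.

Since these points lie on the same component, we have
$\nu(h')\in a\,\nu(h)(\A_f^*)^2\nu(K)$ for some $a\in F_+^*$. Looking
at the component at $v$, we see that $a$ has even valuation at $v$. By
the norm theorem of Hasse and Schilling, $a$ is the norm of an element
of $B^*$, and this element maps to $B^0$. Changing $h'$ in its double
coset, we may therefore assume that $h'h^{-1}$ is the image of an
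element of $SL_1(B)(\A_f^v)$. The algebra $B$ splits at $v_1$. Strong
approximation for $SL_1(B)$ now shows that $[h']=[hg]$ for some
$g\in SL_2(F_{v_1})$.

For $g\in SL_2(F_{v_1})$, the point $[hg]$ at level $K_0(v_1)$ lies on
$\overline X_0$. The edges of the tree of $SL_2(F_{v_1})$ are the
translates of the standard edge by these elements $g$. Sending the
translate by $g$ to $[hg]$ defines a map from the tree to our graph.
Its image is connected and contains both $[h]$ and $[h']$.
\end{proof}

\subsection{\bf The Hecke Correspondence at $v$}

The next Proposition completes the proof of Theorem \ref{spread} when
$D$ is indefinite. The argument is that of \cite{I1} and \cite{I2}. We
give it in the form that we need.

\begin{proposition}\label{glue}
The homomorphism $\rho$ extends at $v$.
\end{proposition}

\begin{proof}
Let $X^c$ be the component of $M_K\otimes_FL$ which is conjugate to $X$
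under $c$, and let $Y^c\to X^c$ be the conjugate $Q$-cover. Their
reductions are the Frobenius twists of $\overline X$ and $\overline Y$.
Since $c^2=1$, the relative $q$-th power Frobenius gives
$Q$-equivariant maps
\begin{equation}\label{frob}
\overline Y\stackrel{\varphi}{\longrightarrow}\overline Y{}^c
\stackrel{\varphi'}{\longrightarrow}\overline Y
\end{equation}
They lie above the maps $\Fr:\overline X\to\overline X{}^c$ and
$\Fr:\overline X{}^c\to\overline X$. The composition $\varphi'\varphi$
is the Frobenius endomorphism of $\overline Y$ over ${\bf F}_{q^2}$. An
equivariant map of torsors identifies its source with the pullback of
its target. Thus $\varphi$ and $\varphi'$ give isomorphisms
$$\overline Y\simeq\Fr^*\overline Y{}^c\ \ \ \ \ \ \ \
\overline Y{}^c\simeq\Fr^*\overline Y$$

Let $Z=\pi_1^{-1}(X)=X_{K_0(v)}$, and take its model over $O_\lambda$
from Proposition \ref{model}. By part {\bf 1)}, the curve $\overline Z$
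is the union of a copy of $\overline X$ and a copy of
$\overline X{}^c$, and $\pi_2$ maps $Z$ to $X^c$. We compare the
$Q$-covers $\pi_1^*Y$ and $\pi_2^*Y^c$ of $Z$. On the first copy they
restrict to $\overline Y$ and $\Fr^*\overline Y{}^c$, which are
identified by $\varphi$. On the second copy they restrict to
$\Fr^*\overline Y$ and $\overline Y{}^c$, which are identified by the
inverse of $\varphi'$.

Let $z$ be a crossing point, and put $x=\pi_1(z)$ and $x'=\pi_2(z)$.
Then $x$ is supersingular. At $z$, our two identifications of
$\overline Y_x$ with $\overline Y{}^c_{x'}$ are $\varphi$ and
$(\varphi')^{-1}$. They coincide exactly when $\varphi'\varphi$ is the
identity on $\overline Y_x$, and this holds by Proposition \ref{split}.
Hence they glue to an isomorphism of $Q$-covers over $\overline Z$.

The model of $Z$ is proper over the complete local ring $O_\lambda$.
Restriction to the special fiber is therefore an equivalence on finite
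\'etale covers (\cite{G}, X.2.1). We obtain an isomorphism
\begin{equation}\label{iso}
\pi_1^*Y\simeq\pi_2^*Y^c
\end{equation}
over $L_\lambda$. The isomorphisms between these two $Q$-covers form a
finite scheme over $L$. It is not empty, and so \eqref{iso} holds over
${\bf C}$ as well.

As noted in subsection 2.2, the map $\pi_2:Z\to X^c$ is the projection
from $\Gamma_{K_0(v)}\backslash\fh$ to $\Gamma_{K'(v)}\backslash\fh$.
Thus $Y^c$ defines a homomorphism $\rho':\Gamma_{K'(v)}\to Q$. By
\eqref{iso}, the restrictions of $\rho$ and $\rho'$ to
$\Gamma_{K_0(v)}$ are conjugate in $Q$. After conjugating $\rho'$ they
are equal.
\end{proof}

\subsection{\bf The Totally Definite Case}

We now prove Theorem \ref{spread} for totally definite $D$, using the
notation of subsection 2.3. The group $\Gamma_K$ is torsion free and
discrete in $PGL_2(F_{v_0})$, and it acts freely on $\Omega$. A
homomorphism $\rho:\Gamma_K\to Q$ defines the analytic $Q$-cover
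$$Y_\rho=\Gamma_K\backslash(\Omega\times Q)$$
of $\Gamma_K\backslash\Omega$. By rigid GAGA this is an algebraic
$Q$-cover of $X_{\widetilde K}$. Conversely, let $Y$ be a $Q$-cover of
$X_{\widetilde K}$ whose pullback to $\Omega$ is trivial. Since
$\Omega$ is connected, the action of $\Gamma_K$ on this pullback is
given by a homomorphism $\rho$, and $Y\simeq Y_\rho$. The cover
determines $\rho$ up to conjugacy. The same holds at every level.

Suppose that $\rho$ extends at $v_1$, by means of $\rho'$. Then
$Y_\rho$ and $Y_{\rho'}$ have isomorphic pullbacks to
$X_{\widetilde K_0(v_1)}$. Apply the indefinite case to $\widetilde D$
and the cover $Y_\rho$. For every $v$ in a progression, we obtain a
$Q$-cover $Y''$ of $X_{\widetilde K'(v)}$ whose pullback to
$X_{\widetilde K_0(v)}$ is isomorphic to that of $Y_\rho$. The map from
$\Omega$ to $X_{\widetilde K'(v)}$ factors through
$X_{\widetilde K_0(v)}$. Hence the pullback of $Y''$ to $\Omega$ is
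trivial, and $Y''\simeq Y_{\rho''}$ for some
$\rho'':\Gamma_{K'(v)}\to Q$. The restrictions of $\rho$ and $\rho''$
to $\Gamma_{K_0(v)}$ define isomorphic covers, and so they are
conjugate. Thus $\rho$ extends at $v$. This completes the proof of
Theorem \ref{spread}. \qed

\section{\bf The Congruence Subgroup Property}

\subsection{\bf Inverting a Progression}

We shall use the following case of Theorem B in \cite{P-R2}.

\begin{theorem}[Prasad--Rapinchuk]\label{pr}
Let $S$ be a set of places of $F$ which contains the real places and a
progression, and contains no finite place at which $D$ ramifies. Then
every subgroup of finite index in $G(O_S)$ is a congruence subgroup.
\end{theorem}

The general statement in \cite{P-R2} has two more hypotheses. One is
the Margulis--Platonov conjecture on the normal subgroups of $G(F)$,
which for quaternion algebras is proved in \cite{Ma}. The other is a
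condition on the progression, which is empty for groups of inner type.

To apply Theorem \ref{pr}, we have to combine the extensions obtained
at the different places into one homomorphism. We use the groups $U$,
$\Lambda$ and $\Lambda_P$ of subsection 2.1.

\begin{proposition}\label{patch}
Let $P$ be a progression of places outside $S_0$ at which $D$ splits
and $U_v=SL_2(O_v)$. Let $\rho:\Lambda\to Q$ be a homomorphism to a
finite group. Suppose that for each $v\in P$ it is the restriction of a
homomorphism $\rho_v:\Lambda_v\to Q$. Then $\ker\rho$ is a congruence
subgroup.
\end{proposition}

\begin{proof}
Let $\widehat G$ be the completion of $G(F)$ in the topology defined by
the subgroups of finite index in $\Lambda$. By strong approximation
there is an exact sequence
$$1\longrightarrow C\longrightarrow\widehat G
\stackrel{\pi}{\longrightarrow}G(\A_0)\longrightarrow1$$
The closures of $\Lambda$, $\Lambda_v$ and $\Lambda_P$ are the
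preimages under $\pi$ of $U$, $U_{\{v\}}$ and $U_P$. We denote them by
$\widehat\Lambda$, $\widehat\Lambda_v$ and $\widehat\Lambda_P$. The
maps $\rho$ and $\rho_v$ extend by continuity to $\widehat\Lambda$ and
$\widehat\Lambda_v$.

We are free to shrink $U$ at finitely many places, and to remove these
places from $P$. The group $\rho^{-1}(\rho(C))$ is open and contains
$C$. Hence we may assume that $\rho(\widehat\Lambda)=\rho(C)$, and we
replace $Q$ by this group. By Lemma \ref{amalgam}, each $\rho_v$ also
has image $Q$.

Put $N=C\cap\ker\rho$, and identify $C/N$ with $Q$. Since
$N=C\cap\ker\rho_v$, this group is normal in each $\widehat\Lambda_v$.
These groups generate $\widehat\Lambda_P$, and so $N$ is normal in
$\widehat\Lambda_P$. We obtain an extension
\begin{equation}\label{ext}
1\longrightarrow Q\longrightarrow\widehat\Lambda_P/N
\longrightarrow U_P\longrightarrow1
\end{equation}
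For each $v\in P$, the map $(\rho_v,\pi)$ is an isomorphism from
$\widehat\Lambda_v/N$ onto $Q\times U_{\{v\}}$. Thus \eqref{ext} has a
homomorphic section $s_v$ over $U_{\{v\}}$. Its image is
$(\ker\rho_v)/N$, which centralizes $Q$. All the $s_v$ restrict to the
same section $s$ over $U$, namely the one with image $(\ker\rho)/N$.

Let $v$ and $v'$ be distinct places in $P$. The commutator of $s_v(g)$
and $s_{v'}(g')$, for $g\in G(F_v)$ and $g'\in G(F_{v'})$, lies in $Q$
and centralizes $Q$. It is therefore multiplicative in $g$, with values
in an abelian group. Since $G(F_v)$ is perfect, it is trivial. Also,
$s_v(G(F_v))$ commutes with $s(U^v)$. It follows that for each finite
subset $T$ of $P$ the formula
$$\bigl((g_v)_{v\in T},u\bigr)\mapsto\prod_{v\in T}s_v(g_v)\cdot s(u)
\ \ \ \ \ \ \ \ u\in\prod_{v\notin T}U_v$$
defines a homomorphic section over $U_T$. These sections are compatible
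as $T$ grows. They define a section over $U_P$ whose image centralizes
$Q$.

Hence $\widehat\Lambda_P/N$ is the direct product of $Q$ and this
image. The projection to $Q$, restricted to $\Lambda_P$, is a
homomorphism which extends $\rho$. The group $\Lambda_P$ is
commensurable with $G(O_{S_0\cup P})$. By Theorem \ref{pr}, the kernel
of this homomorphism is a congruence subgroup. Intersecting it with
$\Lambda$ proves the Proposition.
\end{proof}

\subsection{\bf The Main Theorem}

We can now prove

\begin{theorem}\label{csp}
Let $F$ be a totally real field, and let $D$ be a quaternion division
algebra over $F$ which splits at no more than one real place. Let $S$
be a finite set of places containing the real places. Assume that $D$
splits at every finite place of $S$, and at two or more places of $S$.
Then every subgroup of finite index in $SL_1(D)(O_S)$ contains a
principal congruence subgroup.
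\end{theorem}

\begin{proof}
We can choose $v_0$ in $S$, and a second place $v_1\in S$ at which $D$
splits. The place $v_1$ is finite. Let $\Sigma$ be a subgroup of finite
index in $G(O_S)$. Fix a proper ideal $\fm$ which is prime to $2$ and
to $S$. We may assume that all the elements of $\Sigma$ are congruent
to $1$ modulo $\fm$.

Choose a level $K$ for which $v_1$ is good, and put
$\Delta=H(F)^+\cap K^{v_1}$. This is an $(S_0\cup\{v_1\})$-arithmetic
subgroup of $H(F)$. It is therefore commensurable with the image in
$H(F)$ of $\Sigma\cap G(O_{S_0\cup\{v_1\}})$. Choose a normal subgroup
$\Delta_1$ of finite index in $\Delta$ which is contained in this
image. Let $\rho$ be the quotient map onto $Q=\Delta/\Delta_1$. The
group $\Delta$ contains both $\Gamma_K$ and $\Gamma_{K'(v_1)}$. Hence
the restriction of $\rho$ to $\Gamma_K$ extends at $v_1$. By Theorem
\ref{spread} it extends at every place of a progression $P$.

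Let $U$ be the preimage of $K$ in $G(\A_0)$, and view $\rho$ as a
homomorphism on $\Lambda=G(F)\cap U$. For $v\in P$, the group
$\Lambda'$ of Lemma \ref{amalgam} maps into $\Gamma_{K'(v)}$, and
$\Lambda\cap\Lambda'$ maps into $\Gamma_{K_0(v)}$. By that Lemma,
$\rho$ extends to a homomorphism on $\Lambda_v$. Proposition
\ref{patch} shows that $\rho$ is trivial on the principal congruence
subgroup of $G(O_{S_0})$ of some level $\fn$. We may take $\fn$
divisible by $\fm$. This congruence subgroup lies in $\pm\Sigma$. Since
$-1$ is not congruent to $1$ modulo $\fm$, it lies in $\Sigma$.

Thus $\Sigma$ is open in $G(F)$ for the topology induced from
$G(\A_0)$. It is therefore the intersection of $G(F)$ with its closure.
This closure is an open subgroup of finite index in
$$\prod_{v\in S\smallsetminus S_0}SL_2(F_v)\times
\prod_{v\notin S}G(O_v)$$
It contains the first product, which has no proper subgroup of finite
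index. Hence $\Sigma$ contains a principal congruence subgroup of
$G(O_S)$.
\end{proof}

\section{\bf Hecke Operators on Noncongruence Subgroups}

In this Section $D$ is indefinite. Theorem \ref{csp} applies to each of
the groups $\Lambda_v$. Together with Lemma \ref{amalgam} it gives the
following form of Ihara's lemma. There is no restriction on the group
$Q$, which may be nonabelian and of any order.

\begin{corollary}\label{ihara}
Let $\Lambda$ and $\Lambda'$ be as in Lemma \ref{amalgam}. Suppose that
two homomorphisms $\Lambda\to Q$ and $\Lambda'\to Q$ to a finite group
agree on $\Lambda\cap\Lambda'$. Then the kernel of each one contains a
congruence subgroup of level prime to $v$.
\end{corollary}

Let $R^1$ be the group of elements of norm one in $R$, and let $\Gamma$
be any subgroup of finite index in $R^1$. Let $\Gamma^c$ be the
smallest congruence subgroup which contains $\Gamma$. Let $f$ be a
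function on $\fh$ which is invariant under $\Gamma$ for the usual
action $f\mapsto f|g$ of some integral weight. For $g\in D^*$ of
totally positive norm, define
$$T_gf=\sum_{\gamma\in(\Gamma\cap g^{-1}\Gamma g)\backslash\Gamma}
f|g\gamma\ \ \ \ \ \ \ \ \ \
\mathrm{Tr}\,f=\sum_{\gamma\in\Gamma\backslash\Gamma^c}f|\gamma$$
The next Corollary is Atkin's conjecture for the group $\Gamma$. Its
deduction from Corollary \ref{ihara} follows the argument of Serre in
\cite{T}.

\begin{corollary}\label{atkin}
There is a nonzero ideal $\fn$, depending only on $\Gamma$, with the
following property. Suppose that $g\in R$, and that $\nu(g)$ is a
totally positive generator of a prime $v$ which does not divide $\fn$.
If $\mathrm{Tr}\,f=0$, then $T_gf=0$.
\end{corollary}

\begin{proof}
Let $\Gamma_1$ be the intersection of the conjugates of $\Gamma$ in
$R^1$. Choose $\fn$, divisible by the ramified primes of $D$, so that
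the principal congruence subgroup $\Lambda$ of level $\fn$ has the
smallest possible image in $R^1/\Gamma_1$. Put
$\Gamma_2=\Gamma_1\cap\Lambda$. Then every congruence subgroup of
$\Lambda$ maps onto $\Lambda/\Gamma_2$, and $\Gamma^c=\Gamma\Lambda$.
In particular
\begin{equation}\label{trace}
\sum_{\gamma\in\Gamma_2\backslash\Lambda}f|\gamma=
[\Gamma\cap\Lambda:\Gamma_2]\,\mathrm{Tr}\,f=0
\end{equation}

Put $\Lambda'=g^{-1}\Lambda g$ and $\Gamma_2'=g^{-1}\Gamma_2g$. The
element $g$ is a unit away from $v$. Hence $\Lambda$ and $\Lambda'$ are
the stabilizers in $\Lambda_v$ of two adjacent vertices of the tree,
and Corollary \ref{ihara} applies to them. Consider the map
\begin{equation}\label{goursat}
\Lambda\cap\Lambda'\longrightarrow
\Lambda/\Gamma_2\times\Lambda'/\Gamma_2'
\end{equation}
It is surjective on each factor. Suppose that it is not surjective. By
Goursat's lemma the two factors then have a common nontrivial quotient
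$Q$, such that the two maps to $Q$ agree on $\Lambda\cap\Lambda'$. By
Corollary \ref{ihara}, the map $\Lambda\to Q$ is trivial on a
congruence subgroup. This contradicts the choice of $\fn$.

Thus \eqref{goursat} is surjective, and $\Gamma_2\cap\Lambda'$ maps
onto $\Lambda'/\Gamma_2'$. The function $f|g$ is invariant under
$\Gamma_2'$. By \eqref{trace}, the average of its translates by
$\Lambda'$ is zero. Hence the average of its translates by the subgroup
$\Gamma_2\cap\Lambda'$ of $\Gamma$ is zero, and so is the average of
its translates by $\Gamma$. This last average is a positive multiple of
$T_gf$.
\end{proof}

\begin{thebibliography}{B-M-S}

\bibitem[B-M-S]{B-M-S} H. Bass, J. Milnor and J.-P. Serre, Solution of
the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$
$(n\ge2)$. Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem[Be]{Be} G. Berger, Hecke operators on noncongruence subgroups.
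C. R. Acad. Sci. Paris 319 (1994), 915--919.

\bibitem[B-C]{B-C} J.-F. Boutot and H. Carayol, Uniformisation
$p$-adique des courbes de Shimura: les th\'eor\`emes de \v Cerednik et
de Drinfeld. Ast\'erisque 196--197 (1991), 45--158.

\bibitem[Bu]{Bu} K. Buzzard, Integral models of certain Shimura curves.
Duke Math. J. 87 (1997), 591--612.

\bibitem[Ca]{Ca} H. Carayol, Sur la mauvaise r\'eduction des courbes de
Shimura. Compositio Math. 59 (1986), 151--230.

\bibitem[Ce]{Ce} I. V. Cherednik, Uniformization of algebraic curves by
discrete arithmetic subgroups of $PGL_2(k_w)$ with compact quotients.
Mat. Sbornik 100 (1976), 59--88.

\bibitem[C-V]{C-V} C. Cornut and V. Vatsal, CM points and quaternion
algebras. Doc. Math. 10 (2005), 263--309.

\bibitem[D-T]{D-T} F. Diamond and R. Taylor, Non-optimal levels of mod
$l$ modular representations. Invent. Math. 115 (1994), 435--462.

\bibitem[G]{G} A. Grothendieck, Rev\^etements \'etales et groupe
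fondamental (SGA 1). Lecture Notes in Math. 224, Springer, 1971.

\bibitem[I1]{I1} Y. Ihara, On modular curves over finite fields. In:
Discrete subgroups of Lie groups and applications to moduli (Bombay,
1973), Oxford Univ. Press, 1975, 161--202.

\bibitem[I2]{I2} Y. Ihara, Congruence relations and fundamental groups.
J. Algebra 75 (1982), 445--451.

\bibitem[J]{J} F. Jarvis, Mazur's principle for totally real fields of
odd degree. Compositio Math. 116 (1999), 39--79.

\bibitem[K]{K} M. Kneser, Normalteiler ganzzahliger Spingruppen.
J. Reine Angew. Math. 311/312 (1979), 191--214.

\bibitem[M-S]{M-S} J. Manning and J. Shotton, Ihara's lemma for Shimura
curves over totally real fields via patching. Math. Ann. 379 (2021),
187--234.

\bibitem[Ma]{Ma} G. A. Margulis, On the multiplicative group of a
quaternion algebra over a global field. Soviet Math. Dokl. 21 (1980),
780--784.

\bibitem[Me]{Me} J. Mennicke, On Ihara's modular group. Invent. Math. 4
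(1967), 202--228.

\bibitem[N]{N} J. Nekov\'a\v r, Level raising and anticyclotomic Selmer
groups for Hilbert modular forms of weight two. Canad. J. Math. 64
(2012), 588--668.

\bibitem[P-R1]{P-R1} G. Prasad and A. S. Rapinchuk, Developments on the
congruence subgroup problem after the work of Milnor, Bass and Serre.
In: Collected papers of John Milnor V, Amer. Math. Soc., 2010.

\bibitem[P-R2]{P-R2} G. Prasad and A. S. Rapinchuk, On the congruence
kernel for simple algebraic groups. Proc. Steklov Inst. Math. 292
(2016), 216--246.

\bibitem[R]{R} M. S. Raghunathan, On the congruence subgroup problem,
II. Invent. Math. 85 (1986), 73--117.

\bibitem[S1]{S1} J.-P. Serre, Le probl\`eme des groupes de congruence
pour $SL_2$. Ann. of Math. 92 (1970), 489--527.

\bibitem[S2]{S2} J.-P. Serre, Trees. Springer, 1980.

\bibitem[T]{T} J. G. Thompson, Hecke operators and noncongruence
subgroups (including a letter from J.-P. Serre). In: Group theory
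(Singapore, 1987), de Gruyter, 1989, 215--224.

\bibitem[V]{V} Y. Varshavsky, $p$-adic uniformization of unitary
Shimura varieties II. J. Differential Geom. 49 (1998), 75--113.

\end{thebibliography}

\end{document}
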